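\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Periodic solutions of the Euler equations]{On the full Euler equations with periodic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35L65; Secondary: 35L67, 35Q31, 35B40}
\keywords{Euler equations, periodic data, global existence, Oleinik estimate, resonance}

\begin{abstract}
We prove that the non-isentropic Euler equations in one space dimension have a global weak entropy solution for all periodic initial data of small total variation per period. The proof rests on an Oleinik type estimate whose defect is controlled by the entropy production. We also show that the shocks die out for large times, and we obtain global solutions for a gas in a closed tube.
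\end{abstract}

\maketitle

\section{Introduction}

In Lagrangian coordinates, the one-dimensional flow of an inviscid gas is governed by the system
\begin{equation}\label{Eu}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(e+\frac{u^2}{2}\Big)_t+(pu)_x=0\,.
\end{equation}
The unknown $U=(v,u,s)$ consists of the specific volume, the velocity and the entropy. The internal energy $e=e(v,s)$ is smooth, and $p=-e_v$. We work near a constant state $\bar U=(\bar v,\bar u,\bar s)$ at which
\begin{equation}\label{eos}
e_s>0,\qquad p_v<0,\qquad p_{vv}>0\,.
\end{equation}
These conditions hold for every polytropic gas. The initial data are periodic,
\begin{equation}\label{id}
U(0,x)=U_0(x),\qquad x\in\T=\R/\mathbb Z\,,
\end{equation}
and $\TV$ denotes the total variation over one period. Since shocks can form from smooth data, a global theory requires weak solutions.

\begin{definition}
A function $U:[0,\infty[\,\times\T\to\R^3$ with values near $\bar U$ is a {\bf weak entropy solution} of \eqref{Eu}, \eqref{id} provided that
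\begin{itemize}
\item[(i)] $U\in C([0,\infty[\,,\mathbf L^1(\T))$ and $U(0,\cdot)=U_0$;
\item[(ii)] the equations \eqref{Eu} and the inequality $s_t\geq0$ hold in the sense of distributions.
\end{itemize}
\end{definition}

Nonconstant periodic data have infinite variation on the line, so Glimm's theorem \cite{G} gives a solution for a finite time only. For genuinely nonlinear systems of two equations, including isentropic flow, Glimm and Lax \cite{GL} proved global existence and decay of the variation per period at the rate $1/t$; see also \cite{BCM}. Global existence for the full system \eqref{Eu} has been a well-known open problem since their work.

The obstacle is resonance. Sound waves are reflected again and again by the stationary entropy profile. Majda and Rosales \cite{MR} showed that, to leading order, the two families of sound waves solve Burgers equations coupled by a convolution with $s_x$. This coupling can prevent decay \cite{MRS,P}, and Temple and Young \cite{TY2} have constructed shock-free solutions of \eqref{Eu} which are periodic in space and time. For some other $3\times3$ systems, resonance amplifies the variation of small periodic solutions by an arbitrarily large factor \cite{JMR}. For \eqref{Eu}, a bound on the variation which grows exponentially in time was found in \cite{TY1}. Qu and Xin \cite{QX} proved that data of variation $\ve$ per period have an entropy solution for a time of order $\ve^{-2}$. This is the longest life span known to us for general small data. We show that the life span is infinite.

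\begin{theorem}\label{thm1}
Assume \eqref{eos}. There are constants $\ve_0,C>0$ such that, if
\[
\norm{U_0-\bar U}_{\mathbf L^\infty}+\TV(U_0)\leq\ve,\qquad 0<\ve\leq\ve_0\,,
\]
then \eqref{Eu}, \eqref{id} has a weak entropy solution on $[0,\infty[\,\times\T$. For all $t\geq0$ it satisfies
\begin{equation}\label{main1}
\norm{U(t,\cdot)-\bar U}_{\mathbf L^\infty}+\TV(U(t,\cdot))\leq C\ve,\qquad \TV\big(s(t,\cdot)-s_0\big)\leq C\ve^3\,,
\end{equation}
and, with $U(t,\cdot)$ taken right continuous,
\begin{equation}\label{main2}
|u(t,x)-u(t,y)|+|p(t,x)-p(t,y)|\leq C\ve|x-y|+\gamma(t),\qquad x,y\in\R\,.
\end{equation}
Here $\gamma(t)\to0$ as $t\to\infty$, and $\int_0^\infty\gamma(t)^3dt\leq C\ve^2$.
\end{theorem}

Our starting point is the method of Grunert and Nguyen \cite{GN} for the Burgers--Poisson equation; see \cite{BN,FN,MX} for related scalar equations. They estimate a convolution source by means of a one-sided Lipschitz bound and an integral bound, and then let the decay of positive waves for Burgers' equation absorb it. Two new difficulties arise for \eqref{Eu}. A pointwise Oleinik inequality is false, because a shock that meets a contact discontinuity can emit a centered rarefaction. Moreover the kernel $s_x$ is itself unknown, and every shock changes it.

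We handle both by measuring, in an $\ell^3$ norm, how far the sound waves exceed a fixed Lipschitz bound. Reflections reproduce only a small fraction of this excess. The positive part of the excess is removed by the Oleinik decay, and the negative part turns into shocks, which produce entropy at a cubic rate. The total entropy production is finite, so the cubes of the excess are summable in time. These same cubes bound the change in the variation of $s$.

Several ingredients are borrowed. Adapted Riemann invariants were used for \eqref{Eu} in \cite{TY1,QX}, and were combined with the Glimm--Lax decay in \cite{QX}. Estimating waves by the distance between characteristics goes back to \cite{GL,BC}. Our weight for this distance is a variant of the one in \cite{L}. The control of compression waves by the later formation of shocks appears in \cite{BCa}.

Computations for the asymptotic equations \cite{MRS,SR} suggest that shocks eventually disappear while sound waves persist. We prove the first of these statements for the full system. The entropy converges in $BV$, and every large time limit is a solution with Lipschitz continuous velocity and pressure (Theorem~\ref{thm2}).

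Section~\ref{sec:2} contains the front tracking approximations and their estimates on one time interval of length comparable to $1/\ve$. In Section~\ref{sec:3} we pass to the limit and iterate. The last section treats the large time behavior and the flow between two walls.

\section{Front tracking approximations and a priori bounds}\label{sec:2}

We use parameters
\[
0<\eta<1,\qquad 0<\delta\leq\eta^2,\qquad T=1/\delta\,.
\]
Constants $C$, and those implied by $O(\cdot)$, depend only on $e$ and $\bar U$. The number $\eta$ is taken small in terms of finitely many of them. We write $[f]$ for the right value of $f$ minus the left value at a jump. The superscripts $+$ and $-$ denote positive and negative parts.

\medskip\noindent
{\bf 1. Wave strengths and interactions.}
The characteristic speeds are $\lambda_1=-c$, $\lambda_2=0$, $\lambda_3=c$, where $c=\sqrt{-p_v}$ is regarded as a function of $(p,s)$. After rescaling $t$, $u$ and $e$, we may assume $c(\bar p,\bar s)=1$. By \eqref{eos}, $b=c_p(\bar p,\bar s)>0$. The families $j=1,3$ are called \emph{acoustic}, and their rarefaction curves are given by $ds=0$, $dp=\lambda_j\,du$. Across a 2-wave, or \emph{contact}, $u$ and $p$ are constant. Set
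\[
r_1=\frac b2\Big(u-\int_{\bar p}^p\frac{dq}{c(q,\bar s)}\Big),\qquad
r_3=\frac b2\Big(u+\int_{\bar p}^p\frac{dq}{c(q,\bar s)}\Big)\,.
\]
Then $(r_1,s,r_3)$ are coordinates near $\bar U$. On the surface $s=\bar s$ the rarefaction curves are coordinate lines. The \emph{strength} of a 1-, 2- or 3-wave is $[r_1]$, $[s]$ or $[r_3]$, respectively. Shocks have negative strength.

We recall that the shock curves are smooth and have second order contact with the rarefaction curves, and that the entropy jump across a shock is exactly of third order \cite[Chapters 17, 18]{S}. Hence an acoustic $j$-wave of strength $\sigma$, with states within $C\delta$ of $\bar U$ and left state $U_l$, satisfies
\begin{equation}\label{jumps}
\begin{gathered}
[r_{4-j}]=O(\delta|\sigma|),\qquad[\lambda_j]=\sigma+O(\delta|\sigma|),\\
[s]=-\mathrm{sign}(\lambda_j)\,(\sigma^-)^3\,\Theta_j(U_l,\sigma)\,,
\end{gathered}
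\end{equation}
where $\Theta_j$ is smooth and positive. When two waves interact, the \emph{$j$-error} is the strength of the outgoing $j$-wave minus the sum of the strengths of the incoming $j$-waves.

\begin{lemma}\label{lem:int}
For states within $C\delta$ of $\bar U$ the following estimates hold.
\begin{itemize}
\item[(i)] If acoustic waves $\sigma,\sigma'$ of different families meet, the acoustic errors are $O(\delta|\sigma\sigma'|)$ and the 2-error is $O(|\sigma|^3|\sigma'|+|\sigma'|^3|\sigma|)$.
\item[(ii)] If an acoustic wave $\sigma$ meets a contact $\sigma'$, the acoustic errors are $O(|\sigma\sigma'|)$ and the 2-error is $O(|\sigma|^3|\sigma'|)$.
\item[(iii)] If acoustic waves $\sigma,\sigma'$ of the same family meet, all errors are $O\big(|\sigma\sigma'|(|\sigma|+|\sigma'|)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
The errors are $C^{2,1}$ functions of $(U_l,\sigma,\sigma')$ which vanish when $\sigma\sigma'=0$. They are therefore bounded by $|\sigma\sigma'|$ times the supremum of their mixed derivative in $\sigma,\sigma'$. At $\sigma=\sigma'=0$ this derivative can be computed with rarefaction curves in place of shock curves. In case (iii) it vanishes, since strengths add along a rarefaction curve. In case (i) it vanishes at $U_l=\bar U$, since the two rarefaction flows commute on $s=\bar s$. This proves (iii) and the bounds on the acoustic errors.

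The jumps of $s$ have the same sum before and after the interaction. When an acoustic wave $\sigma$ crosses a wave $\sigma'$, its strength changes by $O(|\sigma\sigma'|)$ and its left state by $O(|\sigma'|)$. By \eqref{jumps}, its entropy jump changes by $O(|\sigma|^3|\sigma'|)$. The wave reflected in case (ii) has entropy jump $O(|\sigma\sigma'|^3)$. The bounds on the 2-errors follow.
\end{proof}

\noindent
{\bf 2. Construction of the approximations.}
Let $W(U)=(v,u,e+u^2/2)$. Denote by $\D$ the set of right continuous periodic functions, with values in a fixed small neighborhood of $\bar U$, such that
\begin{equation}\label{domain}
\TV(r_1)+\TV(r_3)\leq13\delta,\quad \TV(s)\leq\eta\delta,\quad\Big|\int_\T W(U)\,dx-W(\bar U)\Big|\leq\delta\,.
\end{equation}
These functions lie within $C\delta$ of $\bar U$. Given $U_0\in\D$, $0<\nu\leq\delta^2$ and an integer $n$, we construct a periodic piecewise constant function $U^\nu$ on $[0,T]$ by front tracking, following \cite[Chapter 7]{B}.

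Sample $U_0$ on a uniform periodic grid of mesh at most $\nu$. Solve the Riemann problems, and split each rarefaction into fronts of strength at most $\nu$. We start these fronts at a time in $[-\nu,0[$ so close to $0$ that they have not met by $t=0$. At $t=0$ they then occupy distinct points.

Contacts have speed $0$, shocks have the Rankine--Hugoniot speed, and a rarefaction front has the mean of the characteristic speeds on its two sides. There will also be non-physical fronts, of speed $3$, whose strength is $|[U]|$. We change the speed of an acoustic front $\sigma$ by at most $\nu|\sigma|$ so that only two fronts meet at any point. Its speed still lies strictly between the characteristic speeds on its two sides. In particular, two rarefaction fronts of one family never meet. All acoustic speeds have absolute value in $[\frac12,2]$.

At an interaction, an outgoing wave of the same family as an incoming front is kept as a single front. It \emph{continues} the incoming fronts of that family, and it is dropped if its strength is zero. The other outgoing physical fronts are \emph{newborn}, and newborn rarefactions are split as above.

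A \emph{line} is an initial or newborn physical front together with its successive continuations. Its \emph{mass} is the absolute value of its first strength. A front $f$ may carry several lines which have merged, and $g(f)$ denotes their total mass. Initial lines have generation $0$. The generation of a front is the least generation of its lines. The generation of a newborn line is one more than the larger of the generations of the two incoming fronts.

If both incoming fronts are physical and of generation less than $n$, we use the exact Riemann solution. Otherwise we use the simplified solver. It keeps the strengths of the physical fronts, adds them if they belong to one family, and puts the remaining jump into a non-physical front. All errors are then zero. A non-physical front created by $\sigma,\sigma'$ has strength $O(|\sigma\sigma'|)$. When it crosses a front $\sigma$, its strength grows at most by the factor $1+C|\sigma|$.

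\begin{lemma}\label{lem:ft}
If $n$ is large in terms of $\nu$, then $U^\nu$ is defined on $[0,T]$, has finitely many interactions per period, and satisfies $|U^\nu-\bar U|+\TV(U^\nu(t,\cdot))\leq C\delta$. Moreover:
\begin{itemize}
\item[(a)] Per period, the acoustic lines have total mass at most $30\delta$, and the contact lines have total mass at most $3\eta\delta$.
\item[(b)] Let $\mathcal L$ be a set of $j$-lines. Consider the interactions which have an incoming $j$-front, and whose incoming $j$-fronts carry only lines of $\mathcal L$. The absolute values of their $j$-errors add up to at most $C\eta$ times the mass of $\mathcal L$. In particular, a physical front $f$ has strength $|\sigma|\leq2g(f)$.
\item[(c)] Rarefaction fronts have strength at most $2\nu$. The maximal strengths of the non-physical fronts add up to at most $\nu$ per period.
\end{itemize}
\end{lemma}

\begin{proof}
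Multiply the mass of each line of generation $k$ by $2^k$. Let $\hat g(f)$ be the resulting weighted mass of a front. Let $A$ and $B$ be the weighted masses, per period, of the acoustic and the contact lines created so far. By \eqref{jumps} and \eqref{domain}, initially $A\leq26\delta$ and $B\leq2\eta\delta$.

We argue by induction over the interactions. Assume that so far $A\leq30\delta$, $B\leq3\eta\delta$, $|\sigma|\leq2g(f)$, $|U^\nu-\bar U|\leq C_0\delta$, and that (c) holds. In the plane, two lines arrive on different incoming fronts at no more than one interaction. A given line meets at most $CT$ translates of any other line. Summing over the fronts $f'$ met by a given line, or by a given non-physical front, we therefore get
\begin{equation}\label{count}
\sum_{f'\text{ acoustic}}\hat g(f')\leq CTA\leq C,\qquad\sum_{f'\text{ contact}}\hat g(f')\leq CTB\leq C\eta\,.
\end{equation}
By Lemma~\ref{lem:int}, every error is $O(\delta|\sigma\sigma'|)$, except for the acoustic errors in case (ii), which are $O(|\sigma\sigma'|)$. Hence \eqref{count} gives (b), with the next interaction included. It also gives
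\[
A\leq26\delta+CT(\delta A^2+AB)\leq30\delta,\qquad B\leq2\eta\delta+CT\delta A^2\leq3\eta\delta\,,
\]
where the old values of $A,B$ are used in the middle terms.

When two physical fronts meet and the simplified solver is used, $|\sigma\sigma'|\leq4\cdot2^{-n}\hat g(f)\hat g(f')$. By \eqref{count}, the non-physical fronts are thus created with total strength $O(2^{-n})$, and each grows by a bounded factor. Two merging shocks give a shock, and a rarefaction weakens when it merges with a shock. Crossings preserve the sign of a strength, and by \eqref{count} they multiply it by at most $e^{C\eta}\leq2$ altogether. This proves (c) for large $n$.

It follows that $\TV(U^\nu)\leq C\delta$. By (c), the Rankine--Hugoniot conditions hold up to a total defect $O(\nu)$ at each time, so the mean of $W(U^\nu)$ changes by at most $C\nu T\leq C\delta$. These two constants do not depend on $C_0$. A suitable choice of $C_0$ closes the induction.

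Lines of generation $k+1$ are born, finitely many at a time, only where two lines of generation at most $k$ first meet. So each generation $k\leq n$ contains finitely many lines per period. Hence there are finitely many interactions between physical fronts, finitely many non-physical fronts, and finitely many interactions in all.
\end{proof}

For $j=1,3$ let $\mu_j(t)$ be the periodic signed measure which assigns to the position of each $j$-front its strength. At an interaction time we use the incoming fronts.

\medskip\noindent
{\bf 3. Tubes and an Oleinik type inequality.}
We describe the case $j=3$. The case $j=1$ is obtained by reversing the direction of $x$.

From every point we issue a forward \emph{trajectory}. If a 3-front leaves the point, the trajectory follows it, and at the vertex of a fan it follows the leftmost one. Otherwise it moves with speed $c(U^\nu)$ and crosses the fronts of the other kinds. Trajectories which meet coincide afterwards.

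Fix $t^*\in[T/2,T]$, and let $\Phi(t,x)$ be the position at time $t^*$ of the trajectory from $(t,x)$. Then $\Phi(t,\cdot)$ is nondecreasing and $\Phi(t,x+1)=\Phi(t,x)+1$. On each 3-line $\Phi$ is constant, apart possibly from the starting point.

An \emph{arc} is an interval, possibly a single point, which projects injectively to $\T$. The \emph{tube} over an arc $J$ is the set $\{\Phi\in J\}$. Its time slices $I(t)$ are arcs or are empty. A 3-line belongs to the tube if its value of $\Phi$ lies in $J$. We use the following notation:
\begin{itemize}
\item $g=g(J)$ is the mass of all 3-lines of the tube which start before $t^*$, and $\beta=\beta(J)$ is the mass of the newborn ones. Thus $g=|\mu_3(0)|(I(0))+\beta$.
\item $m(t)=\mu_3(t)(I(t))$ is the signed strength in the tube.
\item $\ell(t)=\delta\int_{I(t)}a\,dx$ is the scaled width, with the weight
\[
a=\frac{\sqrt{c(p,\bar s)}}{c(p,s)}=1+O(\delta)\,.
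\]
\item $\rho$ is $\delta$ times the integral over $[0,t^*]$ of the strengths of the 3-rarefaction fronts located at the endpoints of $I(t)$. Thus $\rho\leq4\nu$.
\item $M=g+\max_t\ell(t)$ and $E=\eta M+\beta+\rho$.
\end{itemize}
The next lemma says that, up to the error $E$, a tube behaves as it would for Burgers' equation.

\begin{lemma}\label{lem:tube}
For $0\leq t\leq t^*$,
\begin{equation}\label{tube}
|m(t)-m(0)|+\big|\ell(t)-\ell(0)-\delta t\,m(0)\big|\leq CE\,.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:ft}(b) gives $|m(t)-m(0)|\leq\beta+C\eta g$.

Let $x_1(t)$ be the endpoint of the half-line on which $\Phi(t,\cdot)$ lies to the left of $J$. Let $x_2(t)$ be the endpoint of the half-line on which it lies to the right. A nonempty slice $I(t)$ has endpoints $x_1(t)\leq x_2(t)$. Since $\Phi$ is constant on trajectories, both curves are Lipschitz with slope in $[\frac12,2]$, and they have speed $c$ away from fronts. For almost every time at which one of them lies on a front, that front is thus a 3-front. It is not a shock, because $\Phi$ is locally constant near a shock. Consequently, for almost every $t$,
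\[
\frac{d}{dt}\int_{I(t)}a\,dx=\sum_{\text{fronts in }I(t)}\big([ac]-\lambda[a]\big)+\mathcal R(t),\qquad\delta\int_0^{t^*}|\mathcal R|\,dt\leq C\rho\,,
\]
where $\lambda$ is the speed of the front.

The product $ac$ depends only on $p$, so contacts contribute nothing. At an acoustic front, $[ac]=\frac12[c]+O(\delta|\sigma|)$ and $[a]=-\frac12[c]+O(\delta|\sigma|)$. A 3-front has $\lambda=1+O(\delta)$ and contributes $\sigma+O(\delta|\sigma|)$. A 1-front has $\lambda=-1+O(\delta)$ and contributes $O(\delta|\sigma|)$. A non-physical front contributes at most $C$ times its strength.

The speeds of 1-fronts and of non-physical fronts differ by at least $1$ from the speeds of the trajectories. Each 1-line or non-physical front therefore spends a time at most $\max_t|I(t)|$ in the tube, and at most $CT$ of its translates enter the tube. By Lemma~\ref{lem:ft}, their total contribution to $\ell$ is at most $CT(\delta^2+\nu)\max\ell\leq C\delta\max\ell$. Thus
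\[
\ell(t)-\ell(0)=\delta\int_0^tm(\tau)\,d\tau+O(\delta M+\rho)\,,
\]
and \eqref{tube} follows since $\delta t\leq1$.
\end{proof}

As $|m(0)|\leq g$ and $\eta$ is small, \eqref{tube} implies
\begin{equation}\label{size}
M\leq C\big(\ell(0)+g+\rho\big)\,.
\end{equation}
For $t^*=T$ it also gives $m(T)\leq\ell(T)-\ell(0)+CE$. Inserting \eqref{size}, we obtain the Oleinik type inequality
\begin{equation}\label{Ol}
\mu_j(T)(J)\leq2\delta|J|+C\big(\eta g(J)+\beta(J)\big)+C\nu\qquad\text{for every arc }J\,.
\end{equation}

\medskip\noindent
{\bf 4. Concentration of waves.}
A finite family of arcs is \emph{admissible} if their projections to $\T$ are disjoint. After integer translations, such a family lies in a closed interval of length one. For a signed measure $\mu$ on $\T$ and $k\geq0$, define the \emph{excess}
\[
\E_k(\mu)=\sup\Big(\sum_i\Big(\big(\mu(J_i)-k\delta|J_i|\big)^+\Big)^3\Big)^{1/3},
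\]
where the supremum is over admissible families. The excess is nondecreasing in $\mu$ and nonincreasing in $k$. Moreover, for $\theta>0$,
\begin{equation}\label{rules}
\begin{gathered}
\E_{k+k'}(\mu+\mu')\leq\E_k(\mu)+\E_{k'}(\mu'),\qquad\E_{\theta k}(\theta\mu)=\theta\,\E_k(\mu),\\
\E_k(k\delta\,dx)=0,\qquad\mu(\T)-k\delta\leq\E_k(\mu)\leq|\mu|(\T)\,.
\end{gathered}
\end{equation}

We write $O_3(X)$ for a sequence, indexed by $i$, of $\ell^3$ norm at most $CX$. Quantities attached to the tubes over an admissible family $(J_i)$ carry the index $i$. Their nonempty slices at any time form an admissible family. A point is an endpoint of at most three disjoint arcs, so $\sum\rho_i\leq C\delta$. Together with $\rho_i\leq4\nu$ this gives
\begin{equation}\label{rho}
\rho_i=O_3(\nu^{2/3})\,.
\end{equation}

We shall use the following \emph{sharing inequality}. Suppose that nonnegative amounts $B_y$ are distributed among the indices $i$, and that each index receives shares from at most two of them. Then the amounts received are $O_3(\norm{B}_{\ell^3})$. This follows from $x^3+x'^3\leq(x+x')^3\leq4(x^3+x'^3)$ for $x,x'\geq0$.

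For a fixed acoustic family, put
\[
G(t^*)=\Big(\sum_{y\in\T}g(\{y\})^3\Big)^{1/3}.
\]
Consider fronts of this family, at times up to $t^*$, which carry disjoint sets of lines. Divide them into blocks, and let $y_i\leq y_i'$ be the extreme values of $\Phi$ on the $i$-th block. If $y_1\leq y_1'\leq y_2\leq\dots\leq y_1+1$, then the nonempty arcs $]y_i,y_i'[$ are admissible. The sharing inequality, applied to the lines with $\Phi\in\{y_i,y_i'\}$, yields
\begin{equation}\label{block}
\sum_{f\in\text{ block }i}g(f)\leq g\big(\,]y_i,y_i'[\,\big)+O_3\big(G(t^*)\big)\,.
\end{equation}

Let $G$ be the sum of $G(T)$ over the two acoustic families, so that $G\leq C\delta$. When fronts of masses $g,g'$ merge, $(g+g')^3-g^3-g'^3=3gg'(g+g')$. These increments telescope. By Lemma~\ref{lem:int}, summing over one period,
\begin{equation}\label{merge}
\sum_{\text{interactions of type (iii)}}|\text{errors}|\leq CG^3\,.
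\end{equation}

The main estimate controls the waves inside the strip by the quantity
\begin{equation}\label{X}
X^\nu=\nu^{2/3}+\sum_{j=1,3}\Big(\E_{120}\big(|\mu_j(0)|\big)+\E_{120}\big(-\mu_j(T)\big)\Big)\,.
\end{equation}

\begin{lemma}\label{lem:main}
For both acoustic families and every admissible family of arcs:
\begin{itemize}
\item[(a)] If $t^*=T$, then $M_i\leq C\min_t\ell_i+O_3(X^\nu)$. In particular, $G\leq CX^\nu$.
\item[(b)] If $t^*\in[T/2,T]$, then $\beta_i\leq C\eta\max_t\ell_i+O_3(\eta X^\nu)$.
\item[(c)] For every $t\in[0,T]$ and every arc $I$, one has $|\mu_j(t)|(I)\leq C\delta|I|+CX^\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Widths.} Let $t^*=T$. By \eqref{X},
\[
|m_i(0)|\leq g_i-\beta_i\leq C\ell_i(0)+O_3(X^\nu),\qquad-m_i(T)\leq C\ell_i(T)+O_3(X^\nu)\,.
\]
Hence \eqref{tube} gives
\[
\ell_i(T)\leq C\ell_i(0)+CE_i+O_3(X^\nu),\qquad\ell_i(0)\leq C\ell_i(T)+CE_i+O_3(X^\nu)\,.
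\]
It also shows that $\ell_i(t)$ is within $CE_i$ of a convex combination of $\ell_i(0)$ and $\ell_i(T)$. Therefore $M_i\leq C\min\ell_i+CE_i+O_3(X^\nu)$. Absorbing $\eta M_i$ and using \eqref{rho}, we find a constant $C_1$ such that
\begin{equation}\label{w1}
M_i\leq C_1\big(\min\ell_i+\beta_i\big)+O_3(X^\nu)\,.
\end{equation}
Let $Y$ be the supremum of $\norm{(M_i-2C_1\min\ell_i)^+}_{\ell^3}$ over both acoustic families and all admissible families of arcs, with $t^*=T$. It is finite by \eqref{size}. A tube over a point has $\ell(T)=0$, so $G\leq2Y$.

\emph{Waves hitting a contact.} Let $\Gamma$ be a contact line. For a time interval $Z$, let $\tau(Z)$ be the sum of $g(f)$ over the 1-fronts which hit $\Gamma$ during $Z$. We claim that disjoint intervals $Z_i$, contained in a time interval of length $4$, satisfy
\begin{equation}\label{trace}
\tau(Z_i)\leq C\delta|Z_i|+O_3(Y)\,.
\end{equation}
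By subdividing, we may replace $4$ by $\frac14$. The fronts in question carry disjoint sets of lines, since a 1-line crosses $\Gamma$ at most once. Take as the $i$-th block those which hit during $Z_i$, and order the blocks by time.

At the last of all the hitting times, the trajectories of these fronts lie in an interval of length at most $\frac12$, in the order in which they hit. So \eqref{block} applies to the first family with $t^*=T$. At the last hitting time in $Z_i$, the tube over $]y_i,y_i'[$ lies between two trajectories at distance at most $2|Z_i|$. Thus it has $\min\ell\leq C\delta|Z_i|$, and the definition of $Y$ gives \eqref{trace}.

\emph{Newborn waves.} Consider 3-tubes with any $t^*\in[T/2,T]$, over arcs lying in a closed interval of length one. A 3-line is born either when two 1-fronts merge or when a 1-front hits a contact. By \eqref{merge}, births of the first kind contribute in total at most $CG^3\leq C\delta^2Y$.

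Fix a contact line $\Gamma$, of mass $\kappa_\Gamma$. Let $Z_i$ be the open interval between the first and the last time at which a line of the $i$-th tube is born on $\Gamma$. A line born later lies further to the left, so the $Z_i$ are disjoint. Trajectories stay in their tube and have speed at least $\frac12$, so $|Z_i|\leq2\max_t|I_i(t)|$. At each time all the slices lie in an interval of length $2$. For the same reason, then, all the birth times lie in an interval of length $4$.

The mass born on $\Gamma$ at time $t$ is at most $C\kappa_\Gamma\tau(\{t\})$. For births during $Z_i$ we use \eqref{trace}. For births at the first and the last time we use \eqref{trace} for single points, together with the sharing inequality. So the mass born on $\Gamma$ in the $i$-th tube is at most
\[
\kappa_\Gamma\big(C\max\ell_i+O_3(Y)\big)\,.
\]
The contacts which meet the tubes lie in an interval of length $CT$. Their masses add up to at most $CT\eta\delta=C\eta$. By Minkowski's inequality,
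\begin{equation}\label{source}
\beta_i\leq C\eta\max\ell_i+O_3(\eta Y)\,.
\end{equation}
The same estimate holds for 1-tubes.

\emph{Conclusion.} Insert \eqref{source} into \eqref{w1}. For small $\eta$ we get
\[
M_i\leq2C_1\min\ell_i+O_3(X^\nu+\eta Y)\,.
\]
Hence $Y\leq CX^\nu+C\eta Y$, and so $Y\leq CX^\nu$. This proves (a) and (b). Part (c) follows from (a) and \eqref{block}, applied to the single block of $j$-fronts lying in $I$ at time $t$.
\end{proof}

\noindent
{\bf 5. Entropy estimates.}
Let $\Sigma(t)$ be the sum of $|\sigma|^3$ over the shocks in one period at time $t$. The derivative of $\int_\T s^\nu dx$ is the sum of $-\lambda[s]$ over all fronts. Thus \eqref{jumps} gives
\begin{equation}\label{prod}
\int_0^T\Sigma(t)\,dt\leq C\int_\T\big(s^\nu(T,x)-s^\nu(0,x)\big)\,dx+C\nu T\,.
\end{equation}
The last two lemmas show that the excess controls the change of the entropy profile, and that the shocks in turn control the excess.

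\begin{lemma}\label{lem:s}
For $0\leq t\leq T$ one has $\TV\big(s^\nu(t,\cdot)-s^\nu(0,\cdot)\big)\leq C(X^\nu)^3+C\nu$.
\end{lemma}

\begin{proof}
At any time, the jumps of $s^\nu$ at shocks add up to at most $CG^3$, and those at non-physical fronts to at most $C\nu$. Contacts do not move. It thus suffices to bound the sum of all 2-errors by $CG^3$, and then to apply Lemma~\ref{lem:main}(a).

Interactions of type (iii) are covered by \eqref{merge}. The other 2-errors are bounded by terms $Cg(f)^3g(f')$, where an acoustic front $f$ crosses a front $f'$. Write $g(f')$ as the sum of the masses of its lines, and fix one such line. The fronts $f$ which it crosses carry disjoint sets of lines, and their values of $\Phi$, for $t^*=T$, lie in an interval of length $CT$. So $\sum g(f)^3\leq CTG^3$ along this line. The total mass of the lines in one period is at most $C\delta=C/T$, which completes the proof.
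\end{proof}

\begin{lemma}\label{lem:neg}
If $t^*\in[T/2,T[$ is not an interaction time, then for $j=1,3$,
\[
\E_{14}\big(|\mu_j(0)|\big)\leq C\big(\Sigma(t^*)^{1/3}+R\big),\qquad R=\E_4\big(\mu_j(0)^+\big)+\eta X^\nu+\nu^{2/3}\,.
\]
\end{lemma}

\begin{proof}
Consider the tubes over an admissible family at time $t^*$. By Lemma~\ref{lem:main}(b), \eqref{size} and \eqref{rho},
\begin{equation}\label{Esmall}
E_i\leq C\eta\big(\ell_i(0)+g_i\big)+O_3(R)\,.
\end{equation}
Since $\ell_i(t^*)\geq0$ and $\delta t^*\geq\frac12$, \eqref{tube} gives $-m_i(0)\leq2\ell_i(0)+CE_i$. Also $\mu_j(0)^+(I_i(0))\leq5\ell_i(0)+O_3(R)$. Therefore
\[
g_i=2\mu_j(0)^+(I_i(0))-m_i(0)+\beta_i\leq12\ell_i(0)+CE_i+O_3(R)\,,
\]
and by \eqref{Esmall},
\begin{equation}\label{g13}
g_i\leq13\ell_i(0)+O_3(R)\,.
\end{equation}

Suppose that the arcs are points. Then $\ell_i(t^*)=0$, and \eqref{tube} gives $\ell_i(0)\leq m_i(t^*)^-+CE_i$. With \eqref{Esmall} and \eqref{g13} this yields $g_i\leq Cm_i(t^*)^-+O_3(R)$. Here $m_i(t^*)^-$ is zero or the size of a single shock. Hence
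\[
G(t^*)\leq C\big(\Sigma(t^*)^{1/3}+R\big)\,.
\]

Finally let $(K_i)$ be an admissible family at time $0$. Apply \eqref{block} to the blocks of initial $j$-fronts lying in $K_i$. The tube over $]y_i,y_i'[$ has its initial slice inside $K_i$. So \eqref{g13} gives
\[
|\mu_j(0)|(K_i)\leq14\delta|K_i|+O_3\big(R+G(t^*)\big)\,,
\]
which is the assertion.
\end{proof}

\section{Global existence of weak entropy solutions}\label{sec:3}

We now pass to the limit on $[0,T]$, and then show that the construction can be repeated indefinitely. The limit requires a continuity property of the excess.

\begin{lemma}\label{lem:cont}
Let $\alpha^\nu$ be signed measures on $\T$, of bounded total variation, which converge weakly to $\alpha$. Assume that $\alpha^\nu(J)\geq-o(1)$ uniformly over all arcs $J$. Then $\E_k(\alpha^\nu)\to\E_k(\alpha)$.
\end{lemma}

\begin{proof}
We may assume that $|\alpha^\nu|$ converges weakly. Call an arc \emph{regular} if it covers $\T$, or if its endpoints are not atoms of this limit. On regular arcs $\alpha^\nu(J)\to\alpha(J)$. Any admissible family can be approximated, in length and in $\alpha$-measure, first from inside by compact arcs and then by disjoint regular arcs. Thus $\E_k(\alpha)\leq\liminf\E_k(\alpha^\nu)$.

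For the converse, take nearly optimal families $(J_i^\nu)$ and fix $\theta>0$. The terms $(\alpha^\nu(J_i^\nu)-k\delta|J_i^\nu|)^+$ smaller than $\theta$ contribute $O(\theta^2)$ to the sum of cubes. The number of the other terms is bounded. Along a subsequence, their arcs converge to closed connected subsets of $\T$ with disjoint interiors.

Let $K$ be a component of the union of these limits, and let $K'$ be a regular neighborhood of $K$. For small $\nu$, the set $K'$ consists of the arcs $J_i^\nu$ which converge into $K$, together with a bounded number of further arcs. The latter have measure at least $-o(1)$. Summing over the former, we get
\[
\sum\big(\alpha^\nu(J_i^\nu)-k\delta|J_i^\nu|\big)\leq\alpha(K')-k\delta|K|+o(1)\,.
\]
The terms on the left are positive, so the sum of their cubes is at most the cube of their sum. Now shrink $K'$ to $K$, sum over the components, and let $\theta\to0$.
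\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For a periodic $BV$ function $U$, write $|Dr|=|Dr_1|+|Dr_3|$ and
\[
N(U)=\E_{60}(|Dr|),\qquad P(U)=\E_3\big((Dr_1)^+\big)+\E_3\big((Dr_3)^+\big)\,.
\]
Thus $N$ measures the failure of a Lipschitz bound, and $P$ the failure of an Oleinik inequality.

\medskip\noindent
{\bf 1. The limit on one time interval.}
Let $U_0\in\D$. By Lemma~\ref{lem:ft}, the functions $U^\nu$ have uniformly bounded variation and are uniformly Lipschitz from $[0,T]$ to $\mathbf L^1(\T)$. By Helly's theorem, a subsequence converges in $C([0,T],\mathbf L^1(\T))$ to a function $U$ with $U(0)=U_0$ and
\begin{equation}\label{apriori}
\norm{U(t)-\bar U}_{\mathbf L^\infty}+\TV(U(t))\leq C\delta,\qquad\norm{U(t)-U(t')}_{\mathbf L^1}\leq C\delta|t-t'|\,.
\end{equation}
The Rankine--Hugoniot defects of $U^\nu$ add up to $O(\nu)$ at each time. Also $s^\nu_t\geq0$ except on non-physical fronts. So $U$ is a weak entropy solution on $[0,T]$.

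Passing to a further subsequence, we may assume that $X^\nu\to X$, and that all the measures introduced below converge weakly.

\medskip\noindent
{\bf 2. The initial waves.}
Let $\alpha_j$ and $\alpha_j'$ be the limits of $|\mu_j(0)|$ and $\mu_j(0)^+$. By \eqref{jumps}, the acoustic strengths in each initial Riemann problem satisfy $\sigma_j=[r_j]+O(\delta)(|[r_1]|+|[r_3]|)$. Each of these jumps is the $Dr_j$-measure of a grid cell. Hence, for the function $U_0$,
\[
\alpha_j\leq2|Dr|,\qquad\alpha_j'\leq(Dr_j)^++C\delta|Dr|,\qquad|Dr|\leq2(\alpha_1+\alpha_3)\,.
\]
The last inequality uses the lower semicontinuity of the variation. By \eqref{rules},
\begin{equation}\label{init}
\begin{gathered}
\E_{120}(\alpha_j)\leq2N(U_0),\qquad\E_4(\alpha_j')\leq P(U_0)+C\delta N(U_0),\\
N(U_0)\leq2\E_{14}(\alpha_1)+2\E_{14}(\alpha_3)\,.
\end{gathered}
\end{equation}
By Lemma~\ref{lem:cont}, the excesses of $\alpha_j$ and $\alpha'_j$ are the limits of the excesses of $|\mu_j(0)|$ and $\mu_j(0)^+$.

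\medskip\noindent
{\bf 3. The Oleinik inequality in the limit.}
For $t^*=T$ and $j=1,3$, the maps $J\mapsto g(J)$ and $J\mapsto\beta(J)$ are positive measures $g_j^\nu$ and $\beta_j^\nu$ on $\T$. Put
\[
\omega^\nu=C_2\sum_{j=1,3}\big(\eta g_j^\nu+\beta_j^\nu\big)\,,
\]
with a large constant $C_2$. Let $\omega$ and $\bar\mu_j$ be the limits of $\omega^\nu$ and $\mu_j(T)$. Lemma~\ref{lem:main}(a) and (b) give $\omega^\nu(J_i)\leq C\eta\delta|J_i|+O_3(\eta X^\nu)$. Hence, by Lemma~\ref{lem:cont},
\begin{equation}\label{omega}
\E_{1/2}(\omega)\leq C\eta X\,.
\end{equation}

By \eqref{Ol}, the measures $\zeta_j^\nu=2\delta\,dx+\omega^\nu-\mu_j(T)$ satisfy $\zeta_j^\nu(J)\geq-C\nu$ for all arcs. Their limits $\zeta_j=2\delta\,dx+\omega-\bar\mu_j$ are therefore nonnegative. By \eqref{jumps} and Lemma~\ref{lem:ft}, the measures $Dr_j^\nu(T)$ and $\mu_j(T)$ differ by at most $C\delta g_{4-j}^\nu$ plus a measure of mass $O(\nu)$. Thus $|Dr_j(T)-\bar\mu_j|\leq\omega$, and
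\[
(Dr_j(T))^+\leq2\delta\,dx+2\omega,\qquad\zeta_j\leq2\delta\,dx+2\omega+|Dr(T)|\,.
\]
The first inequality and \eqref{omega} yield
\begin{equation}\label{P}
P(U(T))\leq C\eta X\,.
\end{equation}
Since $-\mu_j(T)\leq\zeta_j^\nu$, the second inequality and Lemma~\ref{lem:cont} yield
\[
\limsup_{\nu\to0}\E_{120}\big(-\mu_j(T)\big)\leq\E_{120}(\zeta_j)\leq N(U(T))+C\eta X\,.
\]
Insert this and \eqref{init} into \eqref{X}, and absorb $C\eta X$. We obtain
\begin{equation}\label{XN}
X\leq C\big(N(U_0)+N(U(T))\big)\leq C\delta\,.
\end{equation}
By periodicity, $\TV(r_j)=2(Dr_j)^+(\T)$. So \eqref{rules}, \eqref{P} and \eqref{XN} give
\begin{equation}\label{V}
\TV(r_1(T))+\TV(r_3(T))\leq12\delta+2P(U(T))\leq12\delta+C\eta\delta\leq13\delta\,.
\end{equation}

\medskip\noindent
{\bf 4. The entropy estimates in the limit.}
Let $H=\int_\T(s(T)-s(0))\,dx\geq0$ be the entropy produced. For each $\nu$, choose a time $t^*$ in Lemma~\ref{lem:neg} with $\Sigma(t^*)\leq2\delta\int_0^T\Sigma\,dt$. From \eqref{prod} and \eqref{init} we get, after absorbing $C\delta N(U_0)$,
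\begin{equation}\label{N}
N(U_0)\leq C\big((\delta H)^{1/3}+P(U_0)+\eta X\big)\,.
\end{equation}
Lemma~\ref{lem:s}, Lemma~\ref{lem:main}(c) and \eqref{jumps} give, for $0\leq t\leq T$,
\begin{equation}\label{step}
\TV\big(s(t)-s(0)\big)\leq CX^3,\qquad|r_j(t,x)-r_j(t,y)|\leq C\delta|x-y|+CX\,.
\end{equation}

\medskip\noindent
{\bf 5. Iteration.}
Fix $\eta$ small enough for all the estimates, including those below. Set $\ve_0=\eta^3/2$ and $\delta=2\ve/\eta$. The data of Theorem~\ref{thm1} then belong to $\D$ and satisfy $\TV(s_0)\leq\eta\delta/2$.

Suppose that the solution has been constructed on $[0,nT]$ by $n\geq1$ applications of Step 1, with $U(kT)\in\D$ for $k<n$. We show that $U(nT)\in\D$. The first condition in \eqref{domain} is \eqref{V}. The third holds because $\int_\T W(U)\,dx$ is conserved. It remains to bound $\TV(s(nT))$.

Write $N_k=N(U(kT))$. Let $X_k$ and $H_k$ be the quantities $X$ and $H$ for the interval $[kT,(k+1)T]$. Since $e_s>0$, the entropy is a smooth function of $W$. Expand it to second order about the conserved mean of $W$. The linear term has mean zero. By \eqref{apriori}, $\int_\T s(t)\,dx$ therefore stays within $C\delta^2$ of a constant, and
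\begin{equation}\label{budget}
\sum_{k<n}H_k\leq C\delta^2\,.
\end{equation}
For $1\leq k\leq n-1$, apply \eqref{N} on the $k$-th interval, \eqref{P} on the preceding one, and \eqref{XN} on both. This gives
\[
N_k^3\leq C\delta H_k+C\eta^3\big(N_{k-1}^3+N_k^3+N_{k+1}^3\big)\,.
\]
By \eqref{apriori}, $N_0$ and $N_n$ are at most $C\delta$. Summing over $k$ and using \eqref{budget} and the smallness of $\eta$, we find
\begin{equation}\label{sum}
\sum_{k<n}X_k^3\leq C\sum_{k\leq n}N_k^3\leq C\delta^3\,,
\end{equation}
with constants independent of $n$. Now \eqref{step} shows that
\[
\TV\big(s(t)-s_0\big)\leq C\delta^3\leq\frac{\eta\delta}{2}\qquad\text{for }0\leq t\leq nT\,.
\]
Hence $U(nT)\in\D$, and the solution is global.

Since $\delta=2\ve/\eta$ with $\eta$ fixed, the last display and \eqref{apriori} give \eqref{main1}. The functions $u$ and $p$ depend smoothly on $(r_1,r_3)$. So \eqref{step} gives \eqref{main2} with $\gamma(t)=CX_k$ for $kT\leq t<(k+1)T$. By \eqref{sum}, $\gamma(t)\to0$ and $\int_0^\infty\gamma^3dt\leq CT\delta^3=C\delta^2$.
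\end{proof}

\section{Disappearance of shocks and flow in a closed tube}\label{sec:4}

The periodic waves of \cite{P,TY2} indicate that decay to a stationary state cannot be expected in general. Nevertheless, the flow always approaches solutions without shocks.

\begin{theorem}\label{thm2}
Let $U$ be the solution constructed in Theorem~\ref{thm1}.
\begin{itemize}
\item[(i)] There is $s_\infty\in BV(\T)$ such that
\[
\norm{s(t,\cdot)-s_\infty}_{\mathbf L^\infty}+\TV\big(s(t,\cdot)-s_\infty\big)\to0\qquad\text{as }t\to\infty\,.
\]
\item[(ii)] Every sequence $t_n\to\infty$ has a subsequence along which $U(t_n+\cdot,\cdot)$ converges in $C_{loc}(\R,\mathbf L^1(\T))$. The limit is a weak solution of \eqref{Eu} on $\R\times\T$ with entropy $s_\infty(x)$. Its velocity and pressure are Lipschitz continuous in $(t,x)$, with constant $C\ve$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{step}, for $t,t'\geq nT$ we have $\TV(s(t)-s(t'))\leq C\sum_{k\geq n}X_k^3$. This tends to zero by \eqref{sum}. The mean of $s$ is nondecreasing and bounded, so it converges. This proves (i).

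The compactness in (ii) follows from \eqref{apriori}. The limit is a weak solution, and its entropy is $s_\infty$ by (i). By \eqref{main2}, it satisfies $|u_x|+|p_x|\leq C\ve$. The first two equations of \eqref{Eu} then give $|v_t|+|u_t|\leq C\ve$. Since $p=p(v,s_\infty(x))$, also $|p_t|\leq C\ve$.
\end{proof}

By reflection, Theorem~\ref{thm1} also applies to a gas between two fixed walls.

\begin{corollary}
Assume \eqref{eos} and $\bar u=0$. Let $U_0$ be defined on $]0,\frac12[$, and suppose that its total variation and $\norm{U_0-\bar U}_{\mathbf L^\infty}$ are sufficiently small. Then \eqref{Eu} has a global weak entropy solution on $]0,\frac12[$ with initial data $U_0$ and
\[
u(t,0+)=u\big(t,\tfrac12-\big)=0\qquad\text{for almost every }t>0\,.
\]
Its reflected extension satisfies the conclusions of Theorems~\ref{thm1} and~\ref{thm2}.
\end{corollary}

\begin{proof}
Extend $v_0,s_0$ to even functions and $u_0$ to an odd function, all of period one. Let $U$ be the solution of Theorem~\ref{thm1}. We need to show that it keeps this symmetry.

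We use the standard Riemann semigroup $\mathcal S$ of \cite[Chapters 8, 9]{B}. For data of small variation on the line, it is the unique $\mathbf L^1$-Lipschitz semigroup which evolves piecewise constant data, for short times, by the Lax solutions of the Riemann problems. By this uniqueness, it commutes with the reflection $x\mapsto-x$, $u\mapsto-u$. It has finite propagation speed, so for $t\leq1$ it also acts on periodic data of small variation per period. For an $\mathbf L^1$-Lipschitz path $w$ of such data it obeys the error estimate
\[
\norm{w(t)-\mathcal S_tw(0)}_{\mathbf L^1(\T)}\leq C\int_0^t\liminf_{h\to0+}\frac{\norm{w(\tau+h)-\mathcal S_hw(\tau)}_{\mathbf L^1(\T)}}{h}\,d\tau\,.
\]
This is \cite[Theorem 2.9]{B}, localized as in \cite[Chapter 9]{B}.

Take for $w$ a time translate of $U^\nu$. In the integrand, an acoustic front contributes $O(\nu|\sigma|)$, a contact contributes nothing, and the non-physical fronts contribute $O(\nu)$ in total. Letting $\nu\to0$, we get $U(t+h)=\mathcal S_hU(t)$ for $t\geq0$ and $0\leq h\leq1$. Hence $U$ is symmetric for all times.

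In particular, the two traces of $u$ at $x=0$ are opposite. The equation $v_t=u_x$ forces them to be equal for almost every $t$, so they vanish. The same holds at $x=\frac12$.
\end{proof}

\end{document}
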